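\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ev}{ev}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\dbar}{\overline{\delta}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
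\newtheorem{remark}[theorem]{Remark}

\title[Depth reduction on hyperplane arrangements]{Depth reduction of polylogarithms on hyperplane arrangements in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goncharov conjectured that a multiple polylogarithm is a linear combination of classical polylogarithms whenever its truncated cobracket vanishes. We prove this, in every weight and in any number of variables, for polylogarithms whose singularities lie on a hyperplane arrangement over $\overline{\FF}_p$. In weight $n$ the arguments of the classical polylogarithms can be taken to be ratios of Moore determinants in at most $n$ linear forms. The proof rests on the asymptotic commutativity of averaging operators in unitary representations of $\GL_n(\FF_q)$.
\end{abstract}

\maketitle

\section{Introduction}

The multiple polylogarithm of weight $n_1+\dots+n_d$ and depth $d$ is the series
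\[
\Li_{n_1,\dots,n_d}(z_1,\dots,z_d)=\sum_{0<m_1<\dots<m_d}\frac{z_1^{m_1}\cdots z_d^{m_d}}{m_1^{n_1}\cdots m_d^{n_d}}\,,\qquad |z_i|<1\,.
\]
For $d=1$ it is the classical polylogarithm $\Li_n$. A basic problem is to decide which linear combinations of these functions can be written, modulo products, in terms of $\Li_n$ alone. The problem is central to Goncharov's approach~\cite{Go1} to Zagier's conjecture on Dedekind zeta values~\cite{Za}: geometry produces cocycles of higher depth, while the conjecture asks for depth~$1$.

Let us recall the expected answer. Multiple polylogarithms with arguments in a field $F$, taken modulo products, form a graded Lie coalgebra $\LL_\bullet(F)$ over $\QQ$ (see Section~\ref{sec:prelim}, and~\cite{KRS} for the connection with $K$-theory). Its cobracket is denoted by $\delta$. The \emph{truncated cobracket} $\dbar$ is the component of $\delta$ in $\bigwedge^2\LL_{\ge2}(F)$. It vanishes on the span $\BB_n(F)$ of the classical polylogarithms, and the depth~$1$ case of Goncharov's Depth Conjecture~\cite[Conjecture~7.6]{Go2} is the converse.

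\begin{conjecture}[Goncharov]\label{conj:depth}
Let $n\ge2$. If $\xi\in\LL_n(F)$ satisfies $\dbar\xi=0$, then $\xi\in\BB_n(F)$.
\end{conjecture}

Over a quadratically closed field this case implies the Depth Conjecture in all depths~\cite{CGRR}. Conjecture~\ref{conj:depth} is classical for $n\le3$. For $n=4$ it follows from the work of Gangl~\cite{Ga} and of Goncharov and Rudenko~\cite{GR}. For $n\ge5$ it is open. In weight~$5$, Charlton, Gangl and Radchenko~\cite{CGR} corrected the Grassmannian polylogarithm by a coboundary so that its truncated cobracket vanishes, and conjectured that the result reduces to~$\Li_5$. In higher depth, Rudenko~\cite{Ru} showed that depth $\lfloor n/2\rfloor$ always suffices, and Matveiakin--Rudenko~\cite{MR} and Charlton~\cite{Ch} settled the case of weight~$6$ and depth~$3$.

The main difficulty in Conjecture~\ref{conj:depth} is to find the arguments of $\Li_n$. One needs many functions $f$ such that both $f$ and $1-f$ factor over a fixed set of letters. In the known low weight cases these functions are built from cross-ratios. We show that for hyperplane arrangements in characteristic $p$ one family of arguments suffices in all weights.

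\smallskip
\noindent\textbf{Notation.}
Throughout, $p$ is a prime, $k=\overline{\FF}_p$, and $q$ is a power of $p$. Coefficients are rational numbers; only the arguments lie in characteristic $p$. Let $m\ge 2$, and let $u_1,\dots,u_{m-2},a,b$ be $\FF_p$-linearly independent elements of a field of characteristic $p$. Write $U$ for the $\FF_p$-span of the $u_i$. We call
\begin{equation}\label{eq:moore}
M_U(a,b)=\prod_{u\in U}\frac{a+u}{b+u}
\end{equation}
the \emph{Moore ratio} of these $m$ elements. We say that an element of $\LL_n(k(t_1,\dots,t_r))$ has \emph{linear singularities} if its symbol can be written using only polynomials of degree~$1$ in $t_1,\dots,t_r$. Every iterated integral $I(w_0;w_1,\dots,w_n;w_{n+1})$ whose entries are polynomials of degree at most~$1$ has this property.

\smallskip
\noindent\textbf{Main results.}
\begin{enumerate}
\item[1)] We prove Conjecture~\ref{conj:depth} for all elements with linear singularities, for every $n$, $r$ and $p$ (Theorem~\ref{thm:main}). If $\xi$ is such an element and $\dbar\xi=0$, then
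\[
\xi=\sum_j c_j\Li_n\big(M_{U_j}(a_j,b_j)\big)\,,\qquad c_j\in\QQ\,,
\]
where each argument is a Moore ratio of at most $n$ polynomials of degree $\le1$. In particular the arguments have degree at most $p^{n-2}$, whatever the arrangement and the number of variables.

\item[2)] We deduce 1) from a statement about the arrangement of all hyperplanes over $\FF_q$ (Theorem~\ref{thm:tensor}). Once $q$ exceeds a bound depending only on $n$ and $p$, the integrable tensors in $S^{n-1}V\otimes V$, where $V$ is the space of letters, are spanned by the symmetric tensors and the tensors $f^{\otimes(n-1)}\otimes(1-f)$ with $f$ a Moore ratio.

\item[3)] We show that Goncharov's polylogarithmic complex, restricted to linear singularities, is exact in degrees $1$ and $2$ for all $n\ge3$ (Corollary~\ref{cor:exact}). We also describe $\BB_n(K)$, for every field $K\supset k$, as the set of values of the elements in 1) (Corollary~\ref{cor:values}).
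\end{enumerate}

These results fall short of Conjecture~\ref{conj:depth} in two respects. We do not treat non-linear singularities, and we prove nothing in characteristic~$0$. In particular, the weight~$5$ conjecture of~\cite{CGR} is not settled here.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Lie coalgebra of multiple polylogarithms}
We use the Lie coalgebra of formal multiple polylogarithms of an infinite field $F$, constructed in~\cite[\S2]{CMRR}. We need the following facts from there.

The space $\LL_n(F)$ is spanned by correlators $\Cor(x_0,\dots,x_n)$ with $x_i\in F$, and it is functorial for embeddings of fields. Correlators are invariant under cyclic permutations and under a common translation of the entries. For $n\ge2$ they are also invariant under a common rescaling. One has $\Cor(0,\dots,0)=\Cor(1,0,\dots,0)=0$. In weight one $\LL_1(F)=F^\times\otimes\QQ$, and $\Cor(x_0,x_1)$ is the class of $x_1-x_0$ if $x_0\ne x_1$. We write $x$ for the class of $x\in F^\times$. Iterated integrals are given by
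\[
I(x_0;x_1,\dots,x_n;x_{n+1})=\Cor(x_1,\dots,x_{n+1})-\Cor(x_0,\dots,x_n)\,.
\]
With indices taken modulo $n+1$ and $a\wedge b=a\otimes b-b\otimes a$, the cobracket is
\begin{equation}\label{eq:cobracket}
\delta\Cor(x_0,\dots,x_n)=\sum_{j=0}^{n}\sum_{i=1}^{n-1}\Cor(x_j,\dots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\dots,x_{j+n})\,.
\end{equation}

For $a\in F$ there is a morphism of Lie coalgebras $\Sp_{t\to a}\colon\LL(F(t))\to\LL(F)$. To apply it to a correlator whose entries are not all equal, one translates the entries and multiplies them by a power of $t-a$ until their values at $a$ are finite and not all equal, and then one evaluates. The defining relations of $\LL_n$ say that, for $n\ge2$,
\begin{equation}\label{eq:rigid}
R\in\LL_n(F(t)),\ \delta R=0\quad\Longrightarrow\quad \Sp_{t\to a}R\text{ does not depend on }a\in F\,.
\end{equation}

The classical polylogarithm is $\Li_n(x)=-\Cor(0,\dots,0,1,x)$, with $n-1$ zeros. For $x\ne0,1$ we have $\Li_1(x)=-(1-x)$, and~\eqref{eq:cobracket} gives
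\begin{equation}\label{eq:deltaLi}
\delta\Li_n(x)=x\wedge\Li_{n-1}(x)\,,\qquad n\ge2\,.
\end{equation}

The next lemma says that no constants of integration occur in our setting. The argument is standard; compare~\cite{CMRR}.

\begin{lemma}\label{lem:inj}
For $n\ge2$ the cobracket is injective on $\LL_n(k(t_1,\dots,t_r))$.
\end{lemma}

\begin{proof}
Let $K$ be an infinite field and let $R\in\LL_n(K(t))$ satisfy $\delta R=0$. Let $R'\in\LL_n(K(t)(s))$ be its image under $t\mapsto s$. By~\eqref{eq:rigid} we have $R=\Sp_{s\to t}R'=\Sp_{s\to0}R'$, and the last element comes from $\LL_n(K)$. Thus $R$ is the image of $\Sp_{t\to0}R$, which again has zero cobracket. By induction on $r$, it suffices to show that $\LL_n(k)=0$.

We claim that $\Cor(x_0^p,\dots,x_n^p)=p^n\Cor(x_0,\dots,x_n)$ in every infinite field of characteristic $p$. This is clear if $n=1$ or if all $x_i$ are equal. Otherwise put $y_0=tx_0+1-t$ and $y_i=tx_i$ for $i\ge1$. By induction on $n$ and~\eqref{eq:cobracket}, the element $\Cor(y_0^p,\dots,y_n^p)-p^n\Cor(y_0,\dots,y_n)$ has zero cobracket. It specializes to $0$ at $t=0$, hence also at $t=1$, which proves the claim. If all $x_i$ lie in $\FF_q$, the claim gives $(q^n-1)\Cor(x_0,\dots,x_n)=0$.
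\end{proof}

\subsection{The symbol}
Let $\partial\colon\LL_n\to\LL_1\otimes\LL_{n-1}$ be the corresponding component of $\delta$. The \emph{symbol} $\Sl\colon\LL_n\to\LL_1^{\otimes n}$ is the identity for $n=1$, and $\Sl=(1\otimes\Sl)\circ\partial$ for $n\ge2$. Let $\tau$ be the transposition of the last two tensor factors. By~\eqref{eq:deltaLi},
\begin{equation}\label{eq:symbolLi}
\Sl\Li_n(f)=-(1-\tau)\big(f^{\otimes(n-1)}\otimes(1-f)\big)\,.
\end{equation}
For a $\QQ$-vector space $V$ we write $S^mV\subset V^{\otimes m}$ for the subspace of symmetric tensors.

\begin{lemma}\label{lem:symbol}
Let $F=k(t_1,\dots,t_r)$.
\begin{enumerate}
\item[(i)] Let $n\ge3$, let $a_i\in\LL_1(F)$ be linearly independent, and let $\xi_i\in\LL_{n-1}(F)$ satisfy $\sum_ia_i\wedge\delta\xi_i=0$. Then $\dbar\xi_i=0$ for all $i$. The tensor $\sum_ia_i\otimes\Sl\xi_i$ is symmetric in the first $n-2$ factors, skew-symmetric in the last two, and killed by alternation over the last three.
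\item[(ii)] The symbol is injective on the kernel of $\dbar$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $n=3$ this restates the hypothesis. Let $n\ge4$. Extend the $a_i$ to a basis of $\LL_1(F)$, put $\xi_i=0$ for the new indices, and write $\delta\xi_i=\sum_ja_j\wedge\xi_{ij}+\dbar\xi_i$. The component of the hypothesis in $\LL_1\otimes\bigwedge^2\LL_{\ge2}$ gives $\dbar\xi_i=0$. The component in $\bigwedge^2\LL_1\otimes\LL_{n-2}$ gives $\xi_{ij}=\xi_{ji}$, so our tensor is symmetric in the first two factors. The co-Jacobi identity for $\xi_i$ now reads $\sum_ja_j\wedge\delta\xi_{ij}=0$. The remaining assertions follow by induction, applied to $\Sl\xi_i=\sum_ja_j\otimes\Sl\xi_{ij}$.

(ii) In weight $2$ this is Lemma~\ref{lem:inj}. If $n\ge3$ and $\dbar\xi=0$, write $\delta\xi=\sum_ia_i\wedge\xi_i$ with independent $a_i$. By the co-Jacobi identity, (i) applies. If $\Sl\xi=0$, then $\Sl\xi_i=0$ for all $i$, and so $\xi_i=0$ by induction. Hence $\delta\xi=0$, and $\xi=0$ by Lemma~\ref{lem:inj}.
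\end{proof}

\subsection{Moore determinants}
Let $U$ be a finite additive subgroup of a field of characteristic $p$, with $\FF_p$-basis $u_1,\dots,u_d$, and put $P_U(x)=\prod_{u\in U}(x+u)$. By a formula of Moore~\cite{Mo},
\[
P_U(x)=\frac{\Delta(u_1,\dots,u_d,x)}{\Delta(u_1,\dots,u_d)}\,,\qquad\text{where}\quad \Delta(x_1,\dots,x_m)=\det\big(x_i^{p^{j-1}}\big)_{1\le i,j\le m}\,.
\]
Indeed, both sides are monic polynomials in $x$ of degree $p^d$ that vanish on $U$. In particular $P_U$ is additive, and therefore
\begin{equation}\label{eq:oneminus}
M_U(a,b)=\frac{P_U(a)}{P_U(b)}\,,\qquad 1-M_U(a,b)=\frac{P_U(b-a)}{P_U(b)}\,.
\end{equation}
So if $a$, $b$ and the elements of $U$ are linear forms, both $M_U(a,b)$ and $1-M_U(a,b)$ factor into linear forms. For example, if $p=2$ and $U=\{0,u\}$, then $M_U(a,b)$ is a cross-ratio of the four points $0$, $a$, $b$, $a+b+u$.

\section{Polylogarithms with linear singularities}\label{sec:results}

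\subsection{Reduction to classical polylogarithms}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $\xi\in\LL_n(k(t_1,\dots,t_r))$ have linear singularities. Then $\dbar\xi=0$ if and only if $\xi$ is a $\QQ$-linear combination of elements $\Li_n(f)$, where each $f$ is a Moore ratio of at most $n$ polynomials of degree $\le1$ in $k[t_1,\dots,t_r]$.
\end{theorem}

The proof is given in Section~\ref{sec:pf_main}. Its main ingredient is a statement of finite linear algebra, which we now formulate.

Let $W$ be a finite-dimensional $\FF_q$-vector space. We regard its elements as linear forms in the polynomial ring $\operatorname{Sym}(W\otimes_{\FF_q}k)$, and write $F_W$ for the fraction field of this ring. Let $\PP(W)$ be the set of one-dimensional subspaces of $W$. The span $V\subset F_W^\times\otimes\QQ$ of the non-zero elements of $W$ has $\PP(W)$ as a basis. We use this basis to identify $V^{\otimes n}$ with the space of functions $\PP(W)^n\to\QQ$.

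\begin{definition}
A tensor $\varphi\in S^{n-1}V\otimes V$ is \emph{integrable} if, for all $v_1,\dots,v_{n-2}\in\PP(W)$, every projective line $\ell\subset\PP(W)$ and every point $b\in\ell$,
\begin{equation}\label{eq:integrable}
\sum_{a\in\ell}\big(\varphi(v_1,\dots,v_{n-2},a,b)-\varphi(v_1,\dots,v_{n-2},b,a)\big)=0\,.
\end{equation}
We denote the space of integrable tensors by $\Pi_n(W)$. A \emph{Moore tensor} is a tensor $f^{\otimes(n-1)}\otimes(1-f)$, where $f$ is a Moore ratio of at most $n$ elements of $W$.
\end{definition}

\begin{theorem}\label{thm:tensor}
For every $n\ge2$ and every $p$ there is a number $q_0(n,p)$ with the following property. If $q\ge q_0(n,p)$, then for every finite-dimensional $\FF_q$-vector space $W$, the space $\Pi_n(W)$ is spanned by $S^nV$ and the Moore tensors.
\end{theorem}

The proof is given in Section~\ref{sec:pf_tensor}.

\begin{remark}\label{rem:size}
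The spaces in these theorems are large. Let $\dim W\ge2$ and $N=|\PP(W)|$. The quotient $(S^{n-1}V\otimes V)/S^nV$ has dimension $(n-1)\binom{N+n-2}{n}$, and~\eqref{eq:integrable} consists of $\binom{N+n-3}{n-2}N(N-1)/q$ equations. Hence
\[
\dim\Pi_n(W)/S^nV=\big(1+O_n(q^{-1})\big)\frac{n-1}{n!}\,N^n\,.
\]
By comparison, there are at most $N^3$ ratios $a/b$ with $a,b\in W$. The factor $N^n$ is reached by letting $U$ in~\eqref{eq:moore} run over subspaces of $W$ that are linear over $\FF_p$ but need not be linear over $\FF_q$.
\end{remark}

\begin{remark}\label{rem:chen}
In the theory of arrangements, $\Pi_n(W)/S^nV$ is a piece of the linear strand of the resolution of the Orlik--Solomon algebra over the exterior algebra, and its dimension is a Chen rank~\cite{SS}. Pencils with three completely reducible fibres, such as~\eqref{eq:oneminus}, are studied there under the name of multinets~\cite{FY}. For a fixed complex arrangement and $n$ large, the Chen ranks are determined by such pencils~\cite{CS,AFRS}. Theorem~\ref{thm:tensor} concerns the opposite regime, in which $n$ is fixed and the arrangement is large. Over $\CC$ the supply of such pencils is far more limited: by~\cite{PY}, they are linear pullbacks from projective spaces of dimension at most~$4$.
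\end{remark}

\subsection{Averaging operators}
The proof of Theorem~\ref{thm:tensor} uses one analytic estimate. Let $T\subset\Mat_n(\FF_p)$ be the algebra of diagonal matrices. Let $\Alg$ be the finite set of subalgebras of $\Mat_n(\FF_p)$ that contain a $\GL_n(\FF_p)$-conjugate of $T$. For $A,B\in\Alg$, let $A\vee B\in\Alg$ be the subalgebra they generate. Put
\[
G_A=(A\otimes_{\FF_p}\FF_q)^\times\subset\GL_n(\FF_q)\,,\qquad e_A=\frac1{|G_A|}\sum_{g\in G_A}g\,.
\]
In a unitary representation of $\GL_n(\FF_q)$, the element $e_A$ acts as the orthogonal projection onto the $G_A$-invariants.

\begin{proposition}\label{prop:commute}
There is a function $\varepsilon(q)$, depending only on $n$ and $p$ and tending to $0$ as $q\to\infty$, such that
\[
\|e_Ae_B-e_{A\vee B}\|\le\varepsilon(q)
\]
for all $A,B\in\Alg$ in every finite-dimensional unitary representation of $\GL_n(\FF_q)$.
\end{proposition}

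The proof is given in Section~\ref{sec:pf_commute}. It follows the multiplicity argument of Sarnak and Xue~\cite{SX}, which also underlies Gowers' work on quasirandom groups~\cite{Gow}.

\subsection{Corollaries}
The first corollary says that a closed polylogarithmic $1$-form with linear singularities has a classical primitive. One does not need to know in advance that it has a primitive in $\LL_n$.

\begin{corollary}\label{cor:exact}
Let $n\ge3$ and $F=k(t_1,\dots,t_r)$. Let $g_i$ be polynomials of degree $1$, and let $\xi_i\in\LL_{n-1}(F)$ have linear singularities. If $\sum_ig_i\wedge\delta\xi_i=0$, then there is a unique $\beta\in\BB_n(F)$ with $\delta\beta=\sum_ig_i\wedge\xi_i$. It is a linear combination of the elements $\Li_n(f)$ of Theorem~\ref{thm:main}.
\end{corollary}

For the second corollary, let $K\supset k$ be any field and let $x\in K^r$. Extending scalars to $K$ and applying the specializations $t_i\to x_i$ in turn gives a morphism of Lie coalgebras
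\[
\ev_x\colon\LL(k(t_1,\dots,t_r))\to\LL(K)\,.
\]
Every element of $\LL_n(K)$ has the form $\ev_x\xi$ for some $r$, $x$ and $\xi$ with linear singularities: write it in terms of correlators and replace each entry by a new variable.

\begin{corollary}\label{cor:values}
Let $n\ge2$. An element of $\LL_n(K)$ lies in $\BB_n(K)$ if and only if it equals $\ev_x\xi$ for some $r$, some $x\in K^r$ and some $\xi$ with linear singularities and $\dbar\xi=0$.
\end{corollary}

Thus, for fields containing $k$, what remains of Conjecture~\ref{conj:depth} is a lifting problem: to show that an element with vanishing truncated cobracket has a lift $\xi$ with linear singularities whose truncated cobracket also vanishes.

\section{Proof of Proposition~\ref{prop:commute}}\label{sec:pf_commute}

Since $\Alg$ is finite, we may fix $A$ and $B$. After conjugating both by an element of $\GL_n(\FF_p)$ we may assume that $T\subset A$. Put $C=A\vee B$. We write $E_{ij}$ for the matrix units. The constants $c_1,c_2,\dots$ below do not depend on $q$.

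\smallskip
\noindent\textbf{Generation.}
Let $\mathbf A,\mathbf B,\mathbf C$ be the unit groups of $A,B,C$, viewed as algebraic groups over $\FF_p$. They are open subsets of affine spaces, so they are smooth and geometrically irreducible. By~\cite[Proposition~2.2]{Bo}, the subgroup $\mathbf H\subset\mathbf C$ generated by $\mathbf A$ and $\mathbf B$ is closed and connected, and $\mathbf H=(\mathbf A\mathbf B)^m$ for some $m\ge1$.

We claim that $\mathbf H=\mathbf C$. The Lie algebra $\mathfrak h$ of $\mathbf H$ over $k$ contains the diagonal matrices and is stable under conjugation by the diagonal torus. Hence it is spanned by matrix units. If $E_{ij},E_{jl}\in\mathfrak h$, then $E_{il}$ is either diagonal or equal to $[E_{ij},E_{jl}]$, so it lies in $\mathfrak h$. Thus $\mathfrak h$ is an associative algebra. It contains $A$ and $B$, hence also $C$. Therefore $\dim\mathbf H\ge\dim\mathbf C$, which proves the claim.

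\smallskip
\noindent\textbf{Point counting.}
By the claim, the multiplication map $Y=(\mathbf A\times\mathbf B)^m\to\mathbf C$ is surjective. There is a dense open subset $\mathbf C_0\subset\mathbf C$ over which its fibres have dimension $\dim Y-\dim\mathbf C$. A variety of dimension $d$ in a fixed affine space, cut out by equations of bounded degree, has $O(q^d)$ points over $\FF_q$ (see~\cite[Lemma~1]{LW}). So each fibre over $\mathbf C_0$ has at most $c_1q^{\dim Y-\dim\mathbf C}$ rational points, and the preimage of $\mathbf C\smallsetminus\mathbf C_0$ has at most $c_1q^{\dim Y-1}$ rational points. Moreover $|G_C|\le q^{\dim\mathbf C}$, and $|Y(\FF_q)|\ge\frac12q^{\dim Y}$ for large $q$.

The element $(e_Ae_B)^m$ of the group algebra of $G_C$ is the image of the uniform probability measure on $Y(\FF_q)$. For large $q$ we can therefore write
\begin{equation}\label{eq:split}
(e_Ae_B)^m=\mu_1+\mu_2\,,\qquad \mu_1,\mu_2\ge0\,,\qquad\max_g\mu_1(g)\le\frac{c_2}{|G_C|}\,,\qquad\sum_g\mu_2(g)\le\frac{c_2}q\,.
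\end{equation}

\smallskip
\noindent\textbf{The norm estimate.}
Let $\rho$ be a non-trivial irreducible unitary representation of $G_C$ with $\rho(e_A)\ne0$. We claim that $\dim\rho\ge q-1$. The algebra $C$ contains $T$, so it is spanned by matrix units. Hence $G_C$ is generated by $G_T$ and the groups
\[
N_{ij}=\{1+cE_{ij}:c\in\FF_q\}\,,\qquad E_{ij}\in C,\ i\ne j\,.
\]
The representation $\rho$ has a non-zero $G_T$-fixed vector but no non-zero $G_C$-fixed vector. So some $N_{ij}$ acts non-trivially, and $\rho$ contains a non-trivial character of $N_{ij}$. The group $G_T$ permutes the $q-1$ non-trivial characters of $N_{ij}$ transitively, so all of them occur. This proves the claim.

By Plancherel's formula and~\eqref{eq:split},
\[
\dim\rho\cdot\|\rho(\mu_1)\|^2\le|G_C|\sum_g\mu_1(g)^2\le c_2\,.
\]
Hence $\|\rho((e_Ae_B)^m)\|\le c_3q^{-1/2}$. The element $(e_Ae_B)^m-e_C$ acts as zero in the trivial representation and in every representation with $\rho(e_A)=0$. It follows that
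\[
\|(e_Ae_B)^m-e_C\|\le c_3q^{-1/2}
\]
in every unitary representation of $G_C$.

Finally, $P=e_A-e_C$ and $Q=e_B-e_C$ are orthogonal projections, with $PQ=e_Ae_B-e_C$ and $(PQ)^m=(e_Ae_B)^m-e_C$. Since $PQP=(PQ)(PQ)^*$ is self-adjoint,
\[
\|PQ\|^{2m}=\|(PQP)^m\|=\|(PQ)^mP\|\le c_3q^{-1/2}\,.
\]
This proves the proposition.\qed

\section{Proof of Theorem~\ref{thm:tensor}}\label{sec:pf_tensor}

We first check that symbols are integrable. The following lemma will be used again in Section~\ref{sec:pf_main}.

\begin{lemma}\label{lem:integrable}
Let $\varphi\in S^{n-1}V\otimes V$. Suppose that $(1-\tau)\varphi$ lies in $\LL_1(F_W)^{\otimes(n-2)}\otimes\delta\LL_2(F_W)$. Then $\varphi$ is integrable.
\end{lemma}

\begin{proof}
Given $b\in\ell$, choose a basis $w_1,w_2,\dots$ of $W$ such that $w_1$ spans $b$ and $w_1,w_2$ span $\ell$. Let $\nu=(\nu_1,\nu_2)\colon F_W^\times\to\ZZ^2$ be the valuation that sends a polynomial to the lexicographically smallest exponent of $(w_1,w_2)$ occurring in it. For $f\ne0,1$, either $\nu(f)=0$, or $\nu(1-f)=0$, or $\nu(f)=\nu(1-f)$. So $\nu_2\otimes\nu_1$ kills every $f\wedge(1-f)$, and these elements span $\delta\LL_2(F_W)$.

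On $\PP(W)$ the valuation $\nu$ takes the value $(1,0)$ at $b$, the value $(0,1)$ on $\ell\smallsetminus\{b\}$, and $0$ elsewhere. Applying $\nu_2\otimes\nu_1$ to the last two factors of $(1-\tau)\varphi$ gives~\eqref{eq:integrable}, in which the term $a=b$ is zero.
\end{proof}

By~\eqref{eq:oneminus} and Lemma~\ref{lem:integrable}, the Moore tensors lie in $\Pi_n(W)$. So does $S^nV$. Give $V^{\otimes n}$ the inner product in which the basis $\PP(W)^n$ is orthonormal. For the rest of this section we fix
\begin{equation}\label{eq:phi}
\varphi\in\Pi_n(W)\text{ orthogonal to $S^nV$ and to all Moore tensors.}
\end{equation}
We have to show that $\varphi=0$ if $q$ is large in terms of $n$ and $p$.

We view $\varphi$ as a function on $W^n$, equal to zero on tuples with a zero entry. We write elements of $W^n$ as columns $v=(v_1,\dots,v_n)^{\mathrm t}$. The group $\GL_n(\FF_q)$ acts on them by $(gv)_i=\sum_jg_{ij}v_j$, so it mixes the $n$ entries of a tuple. It acts unitarily on $\ell^2(W^n)$ by $(g\psi)(v)=\psi(g^{-1}v)$. By construction
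\begin{equation}\label{eq:torus}
e_T\varphi=\varphi\,.
\end{equation}
Put $\varphi_i(v)=\varphi(v_1,\dots,\widehat{v_i},\dots,v_n,v_i)$, so that $\varphi_n=\varphi$ and $\|\varphi_i\|=\|\varphi\|$. The next two lemmas express integrability and orthogonality in terms of the group action.

\begin{lemma}\label{lem:root}
Let $A\in\Alg$ contain $E_{ij}$ for some $i\ne j$. Then $e_A\varphi_i=e_A\varphi_j$.
\end{lemma}

\begin{proof}
The group $G_A$ contains $N_{ij}$, which acts by $v_i\mapsto v_i+cv_j$ and fixes the other entries. It is enough to show that $\varphi_i-\varphi_j$ has sum zero on each $N_{ij}$-orbit. If $v_i$ and $v_j$ are linearly dependent over $\FF_q$, then $\varphi_i=\varphi_j$ on the whole orbit. Otherwise $v_i+cv_j$ runs once through the points other than $[v_j]$ of the line spanned by $v_i$ and $v_j$. Since $\varphi$ is symmetric in its first $n-1$ arguments, the sum vanishes by~\eqref{eq:integrable}.
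\end{proof}

For linear functionals $\lambda,\mu$ on an $\FF_p$-vector space, define integer-valued functions
\[
D(x)=\mathbf 1_{\lambda(x)=0}-\mathbf 1_{\mu(x)=0}\,,\qquad E(x)=\mathbf 1_{\lambda(x)=\mu(x)}-\mathbf 1_{\mu(x)=0}\,.
\]
If the space is $\FF_p^n$ and $g\in\GL_n(\FF_p)$ has rows $g_1,\dots,g_n$, put
\[
c_{\lambda,\mu}(g)=D(g_1)\cdots D(g_{n-1})\,E(g_n)\,.
\]

\begin{lemma}\label{lem:relation}
For all linear functionals $\lambda,\mu$ on $\FF_p^n$ we have
\begin{equation}\label{eq:relation}
\sum_{g\in\GL_n(\FF_p)}c_{\lambda,\mu}(g)\,g^{-1}\varphi=0\,.
\end{equation}
\end{lemma}

\begin{proof}
Fix $v\in W^n$, and let $\pi\colon\FF_p^n\to W$ be the map $x\mapsto\sum_jx_jv_j$. For a subspace $X\subset\FF_p^n$ put
\[
\Sigma(X)=\sum_{x^{(1)},\dots,x^{(n)}\in X}D(x^{(1)})\cdots D(x^{(n-1)})E(x^{(n)})\,\varphi(\pi x^{(1)},\dots,\pi x^{(n)})\,.
\]
For a function $h$ on $X$ write $[h]=\sum_{x\in X,\,\pi x\ne0}h(x)\,[\pi x]\in V$. Then $\Sigma(X)$ is the inner product of $\varphi$ with $[D]^{\otimes(n-1)}\otimes[E]$.

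We claim that $\Sigma(X)=0$. By~\eqref{eq:phi}, it suffices to show that this tensor is either symmetric or a multiple of a Moore tensor. It is symmetric whenever $[D]$ and $[E]$ are linearly dependent. Let $U=X\cap\ker\lambda\cap\ker\mu$ and $Z=X\cap\ker\pi$. There are three cases.

\smallskip
\noindent\textbf{Case 1: $\lambda$ and $\mu$ are linearly dependent on $X$.} Then both are multiples of one functional $\kappa$ on $X$. So $D$ and $E$ are multiples of $\mathbf 1_{\kappa\ne0}$, and $[D]$, $[E]$ are dependent.

\smallskip
\noindent\textbf{Case 2: $\lambda$ and $\mu$ are independent on $X$, and $Z\not\subset U$.} At most one of the three functionals $\lambda$, $\mu$, $\lambda-\mu$ vanishes on $Z$. If a functional does not vanish on $Z$, its kernel meets every coset of $Z$ in exactly $|Z|/p$ elements. So at least two of the three vectors $[\mathbf 1_{\lambda=0}]$, $[\mathbf 1_{\mu=0}]$, $[\mathbf 1_{\lambda=\mu}]$ are equal. Again $[D]$ and $[E]$ are dependent.

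\smallskip
\noindent\textbf{Case 3: $\lambda$ and $\mu$ are independent on $X$, and $Z\subset U$.} Choose $a,b\in X$ with $(\lambda,\mu)(a)=(0,1)$ and $(\lambda,\mu)(b)=(-1,0)$. The kernels of $\lambda$, $\mu$ and $\lambda-\mu$ on $X$ are $U+\FF_pa$, $U+\FF_pb$ and $U+\FF_p(b-a)$. The vectors $\pi a,\pi b$ are independent over $\FF_p$ modulo $\pi U$, and $\dim\pi U\le n-2$. Let $f=M_{\pi U}(\pi a,\pi b)$. Both $D$ and $E$ vanish on $U$, and multiplication by $\FF_p^\times$ acts trivially on $\PP(W)$. So~\eqref{eq:oneminus} gives
\[
[D]=(p-1)|Z|\cdot f\,,\qquad[E]=(p-1)|Z|\cdot(1-f)\qquad\text{in }V\,.
\]
This proves the claim.

\smallskip
Let $\Sigma^\circ(X)$ be the part of $\Sigma(X)$ coming from tuples that span $X$. Then $\Sigma(X)=\sum_{X'\subset X}\Sigma^\circ(X')$, so $\Sigma^\circ(X)=0$ for all $X$ by induction on the dimension. The tuples spanning $\FF_p^n$ are the rows of the matrices $g\in\GL_n(\FF_p)$. Thus $\sum_gc_{\lambda,\mu}(g)\varphi(gv)=0$, which is~\eqref{eq:relation} evaluated at $v$.
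\end{proof}

We now combine these lemmas with Proposition~\ref{prop:commute}. We write $\psi\approx\psi'$ if $\|\psi-\psi'\|\le c\,\varepsilon(q)\|\varphi\|$ for a constant $c$ depending only on $n$ and $p$.

\begin{lemma}\label{lem:descent}
For every $A\in\Alg$ with $A\supset T$ and every $i$ we have $e_A\varphi_i\approx0$.
\end{lemma}

\begin{proof}
We use descending induction on $\dim A$. Assume the statement for all algebras containing $T$ of dimension larger than $\dim A$; for $A=\Mat_n(\FF_p)$ this assumption is empty. We will apply $e_A$ to~\eqref{eq:relation}, so we first compute $e_Ag^{-1}\varphi$ for $g\in\GL_n(\FF_p)$.

Suppose that $gAg^{-1}\not\supset T$. Then $A'=gAg^{-1}\vee T$ contains $T$ and has larger dimension than $A$. By~\eqref{eq:torus}, Proposition~\ref{prop:commute} and the induction hypothesis,
\begin{equation}\label{eq:small}
e_Ag^{-1}\varphi=g^{-1}e_{gAg^{-1}}e_T\varphi\approx g^{-1}e_{A'}\varphi\approx0\,.
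\end{equation}

Suppose next that $gAg^{-1}\supset T$. Then $(E_{ii})_i$ and $(g^{-1}E_{ii}g)_i$ are two complete systems of orthogonal idempotents in $A$. These idempotents are primitive because they have rank one. By the Krull--Schmidt theorem the two systems are conjugate under $A^\times$, up to order. So $g$ is the product of a monomial matrix and an element of $A^\times$. As $T^\times\subset A^\times$, we can write $g=wh$ with $w$ a permutation matrix and $h\in A^\times$. Conversely, every such product satisfies $gAg^{-1}\supset T$, and every such $g$ has exactly $|\mathfrak S_n\cap A^\times|$ factorizations of this form.

Let $h_1,\dots,h_n$ be the rows of $h$, and let the $j$-th row of $w$ be the $\sigma(j)$-th standard basis vector. Then $g$ has rows $h_{\sigma(1)},\dots,h_{\sigma(n)}$. With $i=\sigma(n)$ we get
\[
e_Ag^{-1}\varphi=e_Ah^{-1}w^{-1}\varphi=e_A\varphi_i\,,\qquad c_{\lambda,\mu}(g)=E(h_i)\prod_{j\ne i}D(h_j)\,.
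\]
Each value of $i$ arises from $(n-1)!$ permutations. Applying $e_A$ to~\eqref{eq:relation} and using~\eqref{eq:small}, we obtain
\begin{equation}\label{eq:limit}
\sum_{i=1}^nb_i\,e_A\varphi_i\approx0\,,\qquad\text{where}\quad b_i=\sum_{h\in A^\times}E(h_i)\prod_{j\ne i}D(h_j)\,.
\end{equation}

It remains to choose $\lambda$ and $\mu$. Consider the graph on $\{1,\dots,n\}$ in which $i\ne j$ are joined if $E_{ij}$ or $E_{ji}$ lies in $A$. Let $J$ be a connected component. By Lemma~\ref{lem:root}, the function $\psi_J=e_A\varphi_i$ is the same for all $i\in J$. Take
\[
\lambda(x)=\sum_{j\in J}x_j\,,\qquad\mu(x)=\sum_{j\notin J}x_j\,.
\]
(If the graph is connected then $\mu=0$, which is allowed in Lemma~\ref{lem:relation}.) Since $A$ is spanned by matrix units, the row $h_j$ of an element $h\in A$ is supported in $J$ if $j\in J$, and outside $J$ otherwise. Let $s_j\in\FF_p$ be the sum of its entries. Then
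\[
D(h_j)=E(h_j)=-\mathbf 1_{s_j\ne0}\quad(j\in J)\,,\qquad\quad D(h_j)=\mathbf 1_{s_j\ne0}\,,\quad E(h_j)=0\quad(j\notin J)\,.
\]
Hence $b_i=0$ for $i\notin J$, and $b_i=(-1)^{|J|}n_A$ for $i\in J$, where $n_A$ is the number of $h\in A^\times$ all of whose row sums are non-zero. The identity matrix shows that $n_A\ge1$. So~\eqref{eq:limit} reads $\pm\,n_A|J|\,\psi_J\approx0$. Thus $\psi_J\approx0$ for every component $J$, which completes the induction.
\end{proof}

Taking $A=T$ and $i=n$ in Lemma~\ref{lem:descent} and using~\eqref{eq:torus}, we find that $\|\varphi\|\le c\,\varepsilon(q)\|\varphi\|$. Neither $c$ nor $\varepsilon$ depends on $W$. Choose $q_0(n,p)$ so that $c\,\varepsilon(q)<1$ for all $q\ge q_0(n,p)$. For these $q$ we get $\varphi=0$, and Theorem~\ref{thm:tensor} follows.\qed

\section{Proof of Theorem~\ref{thm:main} and of the corollaries}\label{sec:pf_main}

We first pass to homogeneous coordinates. Embed $k(t_1,\dots,t_r)$ in $F=k(t_0,\dots,t_r)$ by $t_i\mapsto t_i/t_0$. The induced map on $\LL$ has the left inverse $\Sp_{t_0\to1}$, and it takes polynomials of degree~$1$ to ratios of linear forms. A Moore ratio of linear forms is the image of the Moore ratio of the polynomials obtained by setting $t_0=1$. So it suffices to work in $\LL(F)$ with symbols whose entries are linear forms, and to find expressions in terms of Moore ratios of linear forms.

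Only finitely many linear forms occur in any given symbol. We choose $q\ge q_0(n,p)$ so that all of them lie in $W=\FF_qt_0\oplus\dots\oplus\FF_qt_r$. Then $F=F_W$.

\begin{lemma}\label{lem:final}
Let $\eta\in V^{\otimes n}$ lie in $\LL_1(F)^{\otimes(n-2)}\otimes\delta\LL_2(F)$. If $n\ge3$, suppose also that $\eta$ is symmetric in the first $n-2$ factors and is killed by alternation over the last three. Then $\eta=\Sl\beta$, where $\beta$ is a linear combination of elements $\Li_n(f)$ with $f$ a Moore ratio of at most $n$ elements of $W$.
\end{lemma}

\begin{proof}
The tensor $\eta$ lies in $S^{n-2}V\otimes\bigwedge^2V$. The Koszul complex
\[
S^{n-1}V\otimes V\xrightarrow{\ 1-\tau\ }S^{n-2}V\otimes{\textstyle\bigwedge^2}V\longrightarrow S^{n-3}V\otimes{\textstyle\bigwedge^3}V
\]
is exact, where the second map is alternation over the last three factors and the last term is zero for $n=2$. So $\eta=(1-\tau)\varphi$ for some $\varphi\in S^{n-1}V\otimes V$. By Lemma~\ref{lem:integrable}, $\varphi$ is integrable. By Theorem~\ref{thm:tensor},
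\[
\varphi\equiv\sum_jc_j\,f_j^{\otimes(n-1)}\otimes(1-f_j)\pmod{S^nV}
\]
with $c_j\in\QQ$ and Moore ratios $f_j$ of at most $n$ elements of $W$. Since $1-\tau$ kills $S^nV$, formula~\eqref{eq:symbolLi} shows that $\beta=-\sum_jc_j\Li_n(f_j)$ has symbol $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Classical polylogarithms have zero truncated cobracket by~\eqref{eq:deltaLi}. Conversely, suppose that $\dbar\xi=0$. We check that $\eta=\Sl\xi$ satisfies the hypotheses of Lemma~\ref{lem:final}. The first one holds by the definition of the symbol. If $n\ge3$, write $\delta\xi=\sum_ia_i\wedge\xi_i$ with independent $a_i\in\LL_1(F)$. The co-Jacobi identity gives $\sum_ia_i\wedge\delta\xi_i=0$, so the other hypotheses follow from Lemma~\ref{lem:symbol}(i).

Let $\beta$ be given by Lemma~\ref{lem:final}. Then $\xi-\beta$ has zero symbol and zero truncated cobracket. By Lemma~\ref{lem:symbol}(ii), $\xi=\beta$.
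\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
After passing to homogeneous coordinates and collecting terms, we may assume that the $g_i$ are distinct elements of the basis $\PP(W)$ of $V$. By Lemma~\ref{lem:symbol}(i), we have $\dbar\xi_i=0$, and Lemma~\ref{lem:final} applies to $\eta=\sum_ig_i\otimes\Sl\xi_i$. Let $\beta$ be the resulting element. Both $\partial\beta$ and $\sum_ig_i\otimes\xi_i$ lie in $V\otimes\ker\dbar$, and they have the same image $\eta$ under $1\otimes\Sl$. By Lemma~\ref{lem:symbol}(ii) they are equal, so $\delta\beta=\sum_ig_i\wedge\xi_i$. Uniqueness follows from Lemma~\ref{lem:inj}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:values}]
A specialization of $\Li_n(f)$ is zero if $f$ has a zero or a pole at the point in question, and otherwise it is $\Li_n$ of the value of $f$. So if $\xi$ has linear singularities and $\dbar\xi=0$, then $\ev_x\xi\in\BB_n(K)$ by Theorem~\ref{thm:main}. Conversely, $\sum_ic_i\Li_n(x_i)=\ev_x\xi$ for $\xi=\sum_ic_i\Li_n(t_i)$, which has linear singularities and zero truncated cobracket.
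\end{proof}

\end{document}
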